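\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\RP}{\mathbb{R}P^3}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\link}{\operatorname{link}}
\newcommand{\slk}{\operatorname{sl}}

\begin{document}

\title[Periodic links of dynamically convex Reeb flows]{The periodic links of dynamically convex Reeb flows with applications to Finsler geodesic flows on $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which links in $S^3$ can be formed by periodic orbits of a dynamically convex Reeb flow. Apart from the unknot and the positive Hopf link, they are exactly the fibered links with positive fractional Dehn twist coefficients whose Nielsen--Thurston flow has rotation number larger than $1$ along every closed orbit. This is a finite check on the monodromy. For example, the $(p,q)$-cable of a non-trivial knot $K$ occurs if, and only if, $K$ occurs and $q/p>2g(K)$. The same criterion, applied in the double cover of the unit sphere bundle, characterizes the links of closed geodesics of dynamically convex Finsler metrics on $S^2$. The proofs use transverse foliations of surface homeomorphisms and need no non-degeneracy assumption.
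\end{abstract}

\maketitle

\section{Introduction and Main Results}

Since the work of Birman and Williams~\cite{BW} on the Lorenz equations, a basic question about any natural class of flows in dimension three has been which knots its periodic orbits can form. For Reeb flows on the tight sphere $(S^3,\xi_0)$ there is no restriction.

\begin{theo}[Etnyre and Ghrist~\cite{EG}]
There is a Reeb flow on $(S^3,\xi_0)$ whose periodic orbits realize all link types.
\end{theo}

Restrictions appear under convexity or curvature assumptions. A contact form on $S^3$ or $\RP$ is \emph{dynamically convex} if all its contractible closed Reeb orbits have Conley--Zehnder index at least $3$. This holds on strictly convex energy levels in $\R^4$, by Hofer, Wysocki and Zehnder~\cite{HWZ}. By Harris and Paternain~\cite{HP} it also holds for Finsler metrics on $S^2$ with reversibility $r$ and flag curvatures in $((\frac r{r+1})^2,1]$.

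Hryniewicz and Salom\~ao~\cite{HS1} deduced that such a metric has no closed geodesic in the weak flat knot type of the figure eight. Together with Siefring they later excluded the non-trivial symplectically slice knots from dynamically convex flows~\cite{HSS}. The strongest restriction we know of is the following.

\begin{theo}[Hryniewicz and Salom\~ao~{\cite[Theorems 1.2 and 1.3]{HS3}}]\label{thm_HS}
Let $\lambda$ be a dynamically convex contact form on $S^3$. Any two distinct prime closed Reeb orbits have positive linking number, and a prime closed orbit of genus $g$ has self-linking number $2g-1$. Every link of closed orbits is fibered.
\end{theo}

All these conditions are only necessary, and two questions remain.
\begin{enumerate}
\item[a)] Exactly which links are formed by closed orbits of dynamically convex Reeb flows on $S^3$?
\item[b)] Finsler metrics correspond to very special contact forms on $\RP$. Do their closed geodesics obey restrictions beyond those imposed by dynamical convexity?
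\end{enumerate}
We answer both. Every fibered link determines a flow on its exterior, and it turns out that it suffices to test this one flow for dynamical convexity.

\subsection{Main results}

Links are non-empty and oriented, and closed orbits are oriented by the flow. We call a link in $S^3$ \emph{realizable} if it is isotopic to a union of closed orbits of a dynamically convex contact form defining $\xi_0$. The unknot and the positive Hopf link are realized by the Hopf flow, and the negative Hopf link is excluded by Theorem~\ref{thm_HS}. All other fibered links have pages of negative Euler characteristic.

Let $K$ be such a fibered link, and suspend the Nielsen--Thurston representative of its monodromy. If the fractional Dehn twist coefficients at all components of $K$ are positive, this suspension extends to a flow on $S^3$ for which $K$ consists of closed orbits. We call it the \emph{canonical flow} of $K$; see \S~\ref{canonical} for details. Each prime closed orbit $P$ has a rotation number $\rho(P)$, which counts how many turns nearby orbits make around $P$ in one period, relative to a global frame. For Reeb orbits, $\rho(P)>1$ is equivalent to $\mu_{CZ}(P)\geq3$.

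\begin{defi}
A fibered link is \emph{admissible} if its pages have negative Euler characteristic, its fractional Dehn twist coefficients are positive, and $\rho(P)>1$ for every prime closed orbit $P$ of its canonical flow, including the components of the link.
\end{defi}

\begin{theo}\label{main1}
A link in $S^3$ is realizable if, and only if, it is the unknot, the positive Hopf link or an admissible fibered link.
\end{theo}

Admissibility has to be checked on finitely many orbits only, see Remark~\ref{finite_check}. For hyperbolic knots it takes the following form. We write $\link(P,P)$ for the rotation number of $P$ relative to its Seifert framing.

\begin{coro}\label{coro_hyp}
Let $K$ be a hyperbolic fibered knot of genus $g$. Suppose that its monodromy has $N$ prongs along the boundary, and interior singular orbits $Z_i$ with $p_i\geq3$ prongs. Then $K$ is realizable if, and only if, $N>2g$, the fractional Dehn twist coefficient is $1/N$, and
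\begin{equation}\label{hyp_condition}
\link(P,K)-\sum_i(p_i-2)\link(P,Z_i)>2
\end{equation}
for every interior periodic orbit $P$ of the monodromy. In this case the monodromy has no points of period $1$ or $2$, the Alexander polynomial of $K$ is $1-t+O(t^3)$, and $g\geq3$.
\end{coro}

Thus the conditions of Theorem~\ref{thm_HS} are far from sufficient. Even the positive braid knot $10_{152}$ is excluded, since its Alexander polynomial begins with $1-t-t^2$. On the other hand, the $(-2,3,7)$-pretzel knot is realizable, see \S~\ref{corollaries}.

\begin{coro}\label{coro_cable}
Realizable knots are never composite. For coprime $p\geq2$ and $q$, the $(p,q)$-cable of a non-trivial knot $K$ is realizable if, and only if, $K$ is realizable and $q/p>2g(K)$.
\end{coro}

Here $p$ is the longitudinal winding. For instance, the $(2,5)$-cable of the positive trefoil is realizable and its $(2,3)$-cable is not. The statement resembles the criterion $q/p\geq 2g(K)-1$ of Hedden and Hom~\cite{Hedden,Hom} for cables of L-space knots, but the threshold is different.

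Our second result answers b) in the negative. We identify the unit sphere bundles of all Finsler metrics on $S^2$ with $\RP$, and a closed geodesic with its velocity curve. A metric is called dynamically convex if its contact form is.

\begin{theo}\label{main2}
Let $K\subset\RP$ be a link whose preimage $\widetilde K\subset S^3$ is neither an unknot nor a Hopf link. The following are equivalent.
\begin{itemize}
\item[(i)] $K$ is isotopic to a union of closed geodesics of a dynamically convex Finsler metric on $S^2$.
\item[(ii)] $K$ is isotopic to a union of closed orbits of a dynamically convex contact form defining the standard contact structure on $\RP$.
\item[(iii)] $\widetilde K$ is an admissible fibered link.
\end{itemize}
\end{theo}

In particular (iii) holds for closed geodesics of metrics with the pinching considered in~\cite{HS1}, and dynamical convexity alone cannot exclude any further link type. The metrics that we construct are in general neither reversible nor pinched. We do not determine which admissible links occur under the pinching condition itself, or on strictly convex energy levels.

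\subsection{Outline of the main arguments}

\subsubsection{Realizing admissible links}
We slow the canonical flow down near its singular orbits, in the spirit of Gerber and Katok~\cite{GK}. The result is smooth and preserves volume, and it becomes a Reeb flow once the solid tori around the binding are made large. Related constructions of contact forms appear in~\cite{CH,ABHS}. The smoothing may create closed orbits, but these are so long that they rotate more than once.

\subsubsection{Realizable links are admissible}
Nielsen theory shows that closed orbits of the canonical flow persist in the Reeb flow, but it does not control their rotation numbers. Such control is one of the features of Floer homology in mapping classes, see~\cite{CC}. We obtain it by a planar argument, which is insensitive to degeneracies.

First we view the link as a braid around the boundary $L$ of a disk-like global surface of section. Le Calvez's transverse foliations~\cite{LC1} convert dynamical convexity into an inequality for the winding numbers of \emph{pairs} of periodic points. Winding numbers are preserved by Nielsen theory. A second use of transverse foliations converts the inequality back into $\rho>1$, now for the canonical flow of the braid.

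Then the axis $L$ has to be removed. This fails if $L$ is a one-pronged orbit, since then filling it in changes the canonical flow completely. We show that in this case some other axis has smaller linking number with the given link.

\subsubsection{Finsler metrics}
A contact form on $\RP$ comes from a Finsler metric when its linearized flow twists the fibers. If the linearized flow of a planar Hamiltonian rotates at a positive average rate, then averaging produces a direction field which it twists. We straighten this field by an area-preserving change of coordinates, and insert a small copy of the resulting system into one of Katok's metrics~\cite{Katok}.

\section{Preliminaries}

In this section we fix notation and state the known results used below.

\subsection{Rotation numbers and the Conley--Zehnder index}

Let $X$ be a nowhere vanishing vector field on $S^3$. The plane bundle $TS^3/\R X$ has a trivialization, which is unique up to homotopy. For a prime closed orbit $P$ we denote by $\rho(P)\in\R$ the rotation number over one period of the flow induced on the normal directions. It is measured in full turns, relative to this trivialization. The definition also applies to the pronged orbits considered below.

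If $X$ is a Reeb vector field then $\mu_{CZ}(P)\geq 3$ if, and only if, $\rho(P)>1$, also when $P$ is degenerate; see~\cite[\S~2.1]{HS1} and~\cite[\S~2.1]{FH}. Hence dynamical convexity means that $\rho>1$ on all prime closed orbits. We have $\link(P,P)=\rho(P)+\slk(P)$. For flows on $\RP$, all statements about rotation numbers refer to the lift to $S^3$.

\subsection{Canonical flows}\label{canonical}

Let $Y$ be $S^3$ or $\RP$. A \emph{marked open book} is an open book on $Y$, possibly rational if $Y=\RP$, with binding $B_0$, together with a possibly empty link $B_1$ positively transverse to the pages. The exterior $M$ of $B=B_0\cup B_1$ has a fibration $t:M\to\R/\Z$. We assume that the fiber has negative Euler characteristic.

By Thurston's classification~\cite{Thurston}, the fiber is a union of \emph{pieces} of negative Euler characteristic, joined by a minimal system of annuli, and the monodromy has a representative $h$ which permutes them and has the following form.
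\begin{itemize}
\item The first return map to a piece is periodic or pseudo-Anosov. In the second case the boundary circles are blown-up pronged singularities, and only these may have a single prong.
\item The first return map to an annulus preserves each circle of a product foliation, and its rotation number varies monotonically across the annulus.
\end{itemize}
No annulus is flipped, since $Y$ contains no Klein bottle. Let $\psi$ be the suspension flow of $h$ on $M$. The annuli sweep out \emph{twisting regions} $T^2\times[0,1]$ foliated by invariant tori.

Each component of $\partial M$ carries parallel closed orbits. We call the marked open book \emph{positive} if these run along $B$ in the positive direction. This is automatic along $B_1$. Along $B_0\subset S^3$ it says that the fractional Dehn twist coefficients are positive. In the positive case we extend $\psi$ over the solid tori around $B$ by coning off along meridians, and obtain the \emph{canonical flow} on $Y$. It is generated by a nowhere vanishing Lipschitz vector field, smooth away from finitely many closed orbits. Its closed orbits, up to isotopy, and their rotation numbers do not depend on the choices made. A positive marked open book is \emph{admissible} if $\rho>1$ on all prime closed orbits.

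We use two standard facts. The first is due to Fried~\cite{Fried1,Fried2}; see~\cite{Landry} for surfaces with boundary. The second follows from the description of fixed point classes in~\cite{JG}, see also~\cite{Boyland}.
\begin{itemize}
\item[(N1)] Consider the mapping torus of a pseudo-Anosov piece, with or without its singular orbits blown up. If a closed $1$-form is positive on all closed orbits, then there are $a,b>0$ such that its integral over any orbit segment of duration $T$ is at least $aT-b$. A class in $H^1(M;\Z)$ which is positive on all closed orbits of $\psi$ is the class of a fibration transverse to $\psi$. The return map to its fibers is again pseudo-Anosov, respectively periodic, in the mapping torus of each piece.
\item[(N2)] A fixed point of $h^k$ in the interior of a pseudo-Anosov piece, or an isolated one in a periodic piece, has non-zero index and is alone in its Nielsen class. Hence the corresponding class of $f^k$ contains an interior fixed point, for every $f$ isotopic to $h$.
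\end{itemize}

\subsection{Disk-like sections and winding numbers}\label{disks}

A \emph{Hopf orbit} is an unknotted prime closed Reeb orbit with self-linking number $-1$. Let $\lambda$ be dynamically convex on $S^3$. Then Hopf orbits exist~\cite{HWZ}, and each Hopf orbit $L$ binds an open book whose pages are disk-like global surfaces of section~\cite{H}.

After blowing up $L$ and changing time, the flow becomes the suspension of a smooth isotopy of the closed disk $\D$ from the identity to a map $f$, see~\cite[\S~2.3]{FH}. The map $f$ preserves a finite measure with positive smooth density in the interior. We choose the product structure on $\R/\Z\times\D$ so that the circles $\R/\Z\times\{pt\}$ in the boundary are meridians of $L$. The rotation number of the isotopy on $\partial\D$ is then $1/(\rho(L)-1)>0$.

For distinct periodic points $x,y$, let $w(x,y)$ be the mean number of turns of $x-y$ per iterate. If $x$ has minimal period $k$, let $r(x)$ be the rotation number of the linearized isotopy at $x$ over $k$ iterates. An interior fixed point $z$ gives a Hopf orbit. Its linking number with the orbits through a finite invariant set $Q\not\ni z$ is $\sum_{q\in Q}w(q,z)$. The product frame and the global frame differ by one turn per iterate, so the closed orbit through $x$ has rotation number
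\begin{equation}\label{rho_r}
\rho(x)=k+r(x).
\end{equation}

\subsection{Transverse foliations}\label{foliations}

Let $F$ be a homeomorphism of the plane which preserves a finite non-atomic measure of full support. Fix a homotopy class of isotopies from the identity to $F$. It defines mean winding numbers $w_F$ of pairs of periodic points. We assume that $F$ can be blown up at its fixed points and at $\infty$, and denote the corresponding rotation numbers by $r_F$. All are measured counterclockwise in the plane. By Brouwer's theorem $F$ has a fixed point.

By~\cite{BCLR}, for any fixed point $x$ the given class contains a maximal isotopy whose set $\Sing$ of stationary points contains $x$. Any two points of $\Sing$ have $w_F=0$. By Le Calvez's theorem~\cite{LC1} there is an oriented foliation of $\R^2\setminus\Sing$ such that each trajectory is homotopic, with fixed endpoints, to a positively transverse path. It has the following properties, see~\cite{LC1,LC2,LR} and the summary in~\cite[\S~2]{Yan}.
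\begin{itemize}
\item[(F1)] An isolated point $y\in\Sing$ is a sink, a source or a saddle. It is a sink if $r_F(y)>0$ and a source if $r_F(y)<0$. If $F$ is pseudo-Anosov and $r_F(y)=0$ then $y$ is a saddle, and so it has both incoming and outgoing leaves. The same holds at $\infty$ with sinks and sources interchanged.
\item[(F2)] If $\Sing$ is finite, each leaf joins two distinct points of $\Sing\cup\{\infty\}$.
\item[(F3)] If a leaf goes from $y_-$ to $y_+$ and $z\neq y_\pm$ is periodic, then $w_F(z,y_+)\geq w_F(z,y_-)$, where $w_F(z,\infty)=0$. The inequality is strict if the transverse trajectory of $z$ meets the leaf.
\end{itemize}

\section{Proof of Theorem~\ref{main1}}

The construction of contact forms comes first, in \S~\ref{construction}, because it is used in both directions. Necessity is proved in \S~\ref{braids} and \S~\ref{axis}, and the corollaries in \S~\ref{corollaries}.

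\subsection{Reeb models of canonical flows}\label{construction}

\begin{prop}\label{prop_model}
Consider an admissible marked open book on $Y$, and a finite set of closed orbits of its canonical flow which contains $B$. There is a dynamically convex contact form defining the standard contact structure on $Y$ with the following properties, up to isotopy.
\begin{itemize}
\item[(i)] The given orbits are closed Reeb orbits.
\item[(ii)] The Reeb flow is transverse to the pages, and is linear near $B_0$.
\item[(iii)] There are $a,b>0$ such that in time $T$ the linearized flow turns every normal vector by at least $aT-b$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Smoothing.} In the mapping torus of each pseudo-Anosov piece, blow the boundary tori down to pronged orbits. Call these and the interior singular orbits \emph{special}. A special orbit with $p$ prongs has a neighborhood $U$ which is the mapping torus of a rigid rotation of a disk, with area-polar coordinates $(u,x)\in[0,u_0]\times\R/\Z$. There $\psi$ is generated by $\partial_t+X_H$, where
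\[
H=\kappa\, u\sin(2\pi p x),\qquad \kappa>0 .
\]
For small $\delta>0$ replace $H$ by $\chi(u)H$. Here $\chi$ is smooth and non-decreasing, vanishes exactly on $[0,\delta]$, and equals $1$ for $u\geq2\delta$. The new flow is smooth, preserves volume, and is linear on $\{u\leq\delta\}$.

Remove $\{u<\delta/2\}$ around the orbits that came from boundary tori. Give the twisting regions linear flows on their tori, with monotonically varying direction that is constant near the ends. Keep the flow on the periodic pieces, and fill in $B_1$ by solid tori with linear flows. We obtain a smooth vector field $X$ on the exterior $M_0$ of $B_0$. It satisfies $dt(X)=1$, preserves a volume form $\Omega$, and is linear near $\partial M_0$. For small $\delta$ the prescribed orbits are still present, up to isotopy.

\emph{The contact form.} The closed $2$-form $\omega=i_X\Omega$ vanishes on $\partial M_0$. It is exact, because the boundary tori generate $H_2(M_0;\R)$. Near a boundary torus there are coordinates $(s,x,t)$, with $s$ increasing outward and $x$ running along the boundary of the page, in which $\omega=ds\wedge(dx-c\,dt)$ with $c$ constant. Choose a primitive of $\omega$ which differs there from $s(dx-c\,dt)$ by a form with constant coefficients, and add a large multiple of $dt$. The result is a positive contact form $\lambda$ with Reeb vector field parallel to $X$. After translating $s$, near the boundary torus we have
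\[
\lambda=s(dx-c\,dt)+A\,dt,
\]
where $A$ is as large as we please.

Let $\mu=(\mu_x,\mu_t)$, with $\mu_t>0$, be the meridian. Positivity of the marked open book means that $c\mu_t-\mu_x>0$. Hence $\lambda(\mu)$ vanishes at the large value $s_*=A\mu_t/(c\mu_t-\mu_x)$. Extend the collar by the same formula up to $s=s_*$ and collapse the meridians there. This contact cut~\cite{Lerman} gives a contact form on $Y$ satisfying (i) and (ii).

\emph{Rotation numbers.} If $Y=\RP$ we pass to $S^3$. The new vector field is homotopic to the canonical one. A closed orbit which avoids the sets $\{\delta<u\leq2\delta\}$ therefore has the rotation number of a closed orbit of the canonical flow, or a positive integer multiple of it. So it satisfies $\rho>1$.

Now fix a pseudo-Anosov piece. Let $e$ be its unstable line field, and let $\eta$ be the differential of the angle of $e$ relative to the global frame. This is a closed $1$-form on the mapping torus with the special orbits blown up. Its integral over a closed orbit of $\psi$ is a positive multiple of a rotation number, hence positive. By (N1) its integral over any $\psi$-segment of duration $T$ is at least $aT-b$. Since $\psi$ preserves $e$, every vector turns by at least $aT-b-1$ along such a segment.

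A similar bound holds, uniformly in $\delta$, for segments of the new flow in $U\cap\{u>\delta\}$. Such a segment stays in one sector between consecutive zeros of $\sin(2\pi px)$. Hence the integral of $\eta$ along it differs by a bounded amount from the integral along a boundary orbit of $\psi$ for the same time. Moreover, the linearized flow preserves the non-zero vector field $X_{\chi H}$. The angular component of this field is proportional to $(u\chi)'\sin(2\pi px)$, and does not change sign in the sector. So this vector turns by a bounded amount relative to $e$, and then every vector does.

A passage through $U$ which reaches $\{u\leq2\delta\}$ lasts at least a time $\tau(\delta)$, where $\tau(\delta)\to\infty$ as $\delta\to0$. Cut a segment of duration $T$ at the ends of its $n$ complete passages of this kind. Every vector turns by at least $aT-b'(n+1)$, where $b'$ does not depend on $\delta$, and $n\leq T/\tau(\delta)$. For small $\delta$ this is at least $\frac a2T-b'$. No closed orbit stays in $U\cap\{u>\delta\}$. So a closed orbit which meets $\{\delta<u\leq 2\delta\}$ has period at least $\tau(\delta)$, and satisfies $\rho\geq\frac a2\tau(\delta)>1$. Thus $\lambda$ is dynamically convex.

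We have also proved (iii) in the pseudo-Anosov part. It is clear in the periodic pieces and in the linear solid tori. In a twisting region the mean rate of rotation is a linear function of the direction of the flow, and it is positive at both ends. Hence (iii) holds everywhere.

By (iii), small non-degenerate perturbations of $\lambda$ are still dynamically convex, so $\ker\lambda$ is tight by~\cite{HWZ2}. Positive tight contact structures on $S^3$ and on $\RP$ are unique up to isotopy~\cite{El,Et}.
\end{proof}

Taking $B_1=\emptyset$ shows that admissible links are realizable.

\subsection{The canonical flow of a braid of closed orbits}\label{braids}

Let $\lambda$ be a dynamically convex contact form on $S^3$, let $L$ be a Hopf orbit, and let $f$ be as in \S~\ref{disks}.

\begin{lemma}\label{lemma_pairs}
If $x\neq y$ are interior periodic points of $f$ and $f^k(x)=x$, then
\begin{equation}\label{pairs}
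k\,\big(w(x,y)+1\big)>1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $F=f^k$, with the iterated isotopy followed by $k-1$ positive full turns. By~\eqref{rho_r}, an interior fixed point $z$ of $F$ with minimal $f$-period $j$ has $r_F(z)=\frac kj\rho(z)-1>0$. Also $r_F(\infty)>0$.

Take a maximal isotopy with $x\in\Sing$. Suppose $\Sing$ accumulates at a point of the closed disk. Pairs of points of $\Sing$ do not wind, so a limit of directions of chords is an eigenvector of $dF$ which does not wind either. Then the rotation number at this point vanishes, or that of $\partial\D$ if the point lies on the boundary. This contradiction shows that $\Sing$ is finite.

By (F1) all points of $\Sing$ are sinks and $\infty$ is a source. By (F2) the basins of the sinks partition the plane into open sets. Hence $\Sing=\{x\}$, and all leaves go from $\infty$ to $x$. Now (F3) gives $0<w_F(y,x)=kw(x,y)+k-1$.
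\end{proof}

\begin{prop}\label{prop_braid}
Let $Q$ be a finite invariant set of at least two interior points of $\D$. The open book with binding $L$, marked by the orbits through $Q$, is admissible.
\end{prop}

We first set up notation, which is also used in \S~\ref{axis}. View the Nielsen--Thurston representative $h$ as a map of $\D$ isotopic to $f$ relative to $Q$. A piece $C$, of period $d$, is a disk with at least two holes. Collapse its holes to \emph{marked points} and send its outer boundary to $\infty$. Then $h^d$ induces an area-preserving homeomorphism $\hat h$ of a plane $\hat C$, which is pseudo-Anosov or a rigid rotation.

The numbers $w$ and $r$ descend to $\hat C$. At a marked point or at $\infty$, $r$ is the rotation number of the corresponding boundary circle. Periods always refer to $h$, so that $\infty$ has period $d$. We define $\rho(x)$ by~\eqref{rho_r} for all periodic points $x\in\hat C\cup\{\infty\}$.

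\begin{proof}
It suffices to show that $\rho(x)>1$ for all these points. Indeed, this covers the closed orbits inside the pieces and those through $Q$. On an invariant torus in a twisting region, or around an orbit through $Q$, the rotation number of a closed orbit is a positive integer multiple of a number lying between two such values. For the outermost piece, $\rho(\infty)>1$ says that the twist coefficient $c=r(\infty)$ is positive. Then $L$ has rotation number $1+1/c$ in the canonical flow, and the closed orbits around it have multiples of this number.

\emph{Step 1. Inequality~\eqref{pairs} passes to $\hat C$.} Let $x\neq y$ be periodic points of $\hat C$, and let $k$ be the minimal period of $x$. If $\hat h$ is a rotation, assume that $y$ is marked, and that $x$ is marked or is the center of a non-trivial rotation.

We first replace $x$ by a fixed point $x'$ of $h^k$ which lies in $Q$ or is of the kind described in (N2). If $x$ is not marked, take $x'=x$. Otherwise the corresponding hole is invariant under $h^k$, and surrounds either a single point of $Q$ or a further piece. In the latter case choose a fixed point in the plane of that piece, and choose a marked one if the map there is the identity. Repeating this finitely many times we find $x'$.

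By (N2), $f^k$ has a fixed point $x''$ such that $Q\cup\{x'\}$ and $Q\cup\{x''\}$ describe the same braid for the $k$-th iterates. So, after a conjugation, $f^k$ and $h^k$ are isotopic relative to $Q\cup\{x'\}$. If $y$ is marked, replace it by a point of $Q$ in its hole. If not, $y$ is alone in its Nielsen class for an iterate of $h^k$, also relative to $Q\cup\{x'\}$, and this class persists. In both cases $f$ has a periodic point $y''$ with $w(x'',y'')=w(x,y)$. Lemma~\ref{lemma_pairs} now gives~\eqref{pairs} for $x$ and $y$.

\emph{Step 2. Periodic pieces.} Suppose that $\hat h$ is a rotation by $r_0$ turns. Apply Step 1 with $x$ its center, or any marked point if $\hat h$ is the identity, and with $y$ another marked point. We get $d+r_0>1$. Every value of $\rho$ on $\hat C\cup\{\infty\}$ is a positive integer multiple of $d+r_0$.

\emph{Step 3. Pseudo-Anosov pieces.} Let $x\in\hat C$ have minimal period $k$, and let $F=\hat h^{k/d}$ with $k-1$ full turns added to its isotopy. By Step 1, $w_F(x,y)>0$ for every periodic $y\neq x$. So a maximal isotopy fixing $x$ has $\Sing=\{x\}$. By (F2) and (F3) all leaves go from $\infty$ to $x$. By (F1) this forces $r_F(x)>0$ and $r_F(\infty)>0$. The first inequality reads $\rho(x)>1$. Taking for $x$ a fixed point of $\hat h$, the second reads $\rho(\infty)>1$.
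\end{proof}

\subsection{Removing the axis}\label{axis}

Let $K$ be a realizable link other than the unknot and the Hopf link. We choose a dynamically convex form realizing $K$, and a Hopf orbit $L$ of this form, as follows.
\begin{itemize}
\item If $K$ has an unknotted component, let $L$ be one. It is a Hopf orbit by Theorem~\ref{thm_HS}.
\item Otherwise choose the pair so that $\link(K,L)$ is minimal, among all dynamically convex forms realizing $K$ and all their Hopf orbits.
\end{itemize}
Let $Q$ be the intersection of $K\setminus L$ with a page. In both cases $\#Q\geq2$. By Proposition~\ref{prop_braid} we get an admissible marked open book with $B=K\cup L$. Let $\psi$ be its canonical flow.

\begin{lemma}\label{lemma_descent}
Assume that $Q$ contains no fixed point. Let $C$ be a piece of period $1$ with $r(\infty)\leq1$, and let $D$ be the disk enclosed by its outer boundary. Then $h$ has a fixed point $z\in D$ with $w(q,z)\leq 1$ for all $q\in Q\cap D$. If $C$ is pseudo-Anosov or $r(\infty)<1$, then $z$ can be chosen so that one of these inequalities is strict.
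\end{lemma}

\begin{proof}
We first find a fixed point $y\in\hat C$ with $r(y)\leq1$ and $w(x,y)\leq1$ for all marked $x\neq y$, with strictness as claimed. If $\hat h$ is a rotation, take its center.

If $\hat h$ is pseudo-Anosov, subtract one full turn from its isotopy and consider a transverse foliation. By (F1), $\infty$ is a sink or a saddle. So there is a leaf $\ell$ going from some $y\in\Sing$ to $\infty$. Then $r(y)\leq1$ by (F1), and $w(x,y)\leq1$ by (F3).

To see strictness, lift $\ell$ and the maximal isotopy to the universal cover of $\hat C\setminus\Sing$. The lifted leaf and its image have the same ends and bound a closed strip. If this strip contained no lift of a marked point, then $\hat h(\ell)$ would be homotopic to $\ell$ relative to the marked points and $y$. This is impossible, since a pseudo-Anosov map preserves the homotopy class of no essential arc. So the transverse trajectory of some marked point $x$ meets $\ell$, and $w(x,y)<1$.

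If $y$ is not marked, take $z=y$. Otherwise its hole contains a further piece $C'$ of period $1$, because $Q$ has no fixed point. If $C'$ satisfies $r(\infty)\leq1$, we find $z$ inside it by induction on the number of pieces. If not, the rotation number passes through $1$ in the annulus between $C$ and $C'$. Take $z$ on a circle with this rotation number. Then $w(q,z)=1$ for all $q$ inside the hole. In either case, for $q$ outside the hole $w(q,z)$ is one of the numbers $w(x,y)$.
\end{proof}

Suppose that $L\not\subset K$, and let $c$ be the value of $r(\infty)$ for the outermost piece. We claim that
\begin{equation}\label{twist_bound}
c\geq1,\quad\text{and}\quad c>1\ \text{ if the outermost piece is pseudo-Anosov.}
\end{equation}
Otherwise Lemma~\ref{lemma_descent} gives a fixed point $z$ of $h$ with $\sum_{q\in Q}w(q,z)<\#Q=\link(K,L)$. Proposition~\ref{prop_model} provides a dynamically convex form which realizes $K$ together with the orbit of $z$. The latter is a Hopf orbit, and this contradicts the choice of $L$.

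\begin{proof}[End of the proof of Theorem~\ref{main1}]
Let $P$ be a closed orbit of $\psi$ in the exterior $M$ of $K\cup L$. By Proposition~\ref{prop_model} the link $K\cup P$ is realizable, so $\link(P,K)>0$ by Theorem~\ref{thm_HS}. By (N1) the class $\link(\cdot,K)$ is represented by a fibration of $M$ transverse to $\psi$.

If $L\subset K$, its fibers are the pages of $K$ and the return map is in Nielsen--Thurston form. Thus $\psi$ is the canonical flow of $K$, and $K$ is admissible.

Suppose now that $L\not\subset K$. The fibers meet the torus around $L$ in meridians, and capping these off gives the pages of $K$. Only the outermost piece is affected. Let $W$ be the union of its mapping torus with the solid torus around $L$.

\medskip\noindent\textbf{Case 1:} the outermost piece is pseudo-Anosov. Let it have $p$ prongs along $\partial\D$. The closed orbits traced by their feet cross a meridian of $L$ exactly $pc$ times, and this integer is at least $2$ by~\eqref{twist_bound}. After the capping disks are collapsed to points, the return map on the pages of $K$ in $W$ therefore has no interior one-pronged point. So it is pseudo-Anosov, with $L$ as a periodic orbit.

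\medskip\noindent\textbf{Case 2:} the outermost piece is periodic. Write $c=m/n$ in lowest terms. Then $W$ is the complement of neighborhoods of some fibers in the Seifert fibration of $S^3$ by $(n,m)$-curves, and the return map in $W$ is periodic.

We check that $W$ is not a solid torus. If $\partial W$ is connected, the holes of the piece form one free orbit. Then $n\geq2$, and $m>n$ by~\eqref{twist_bound}, so $W$ is the exterior of a non-trivial torus knot. Consequently the pages of $K$ meet $W$ in surfaces of negative Euler characteristic, unless $W\cong T^2\times[0,1]$.

In this last case $W$ is the exterior of a Hopf link. Since $K$ has no unknotted component, $W$ is adjacent to twisting regions on both sides, and forms one product region with them. The directions of the flow on the tori of this region lie in the half-plane where $\link(\cdot,K)>0$. Making them vary monotonically, with the same end values, can only shrink the set of directions that occur. If two periodic pieces are now joined without twisting, merge them.

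\medskip
In both cases we have obtained the canonical flow of $K$. Each of its closed orbits is a closed orbit of $\psi$, up to isotopy, with the same rotation number. Near $K$ the two flows agree, so the twist coefficients of $K$ are positive. Hence $K$ is admissible.
\end{proof}

\begin{remark}\label{finite_check}
In a pseudo-Anosov piece, $\rho$ is the integral of the closed form $\eta$ from the proof of Proposition~\ref{prop_model}. So it is enough to test the special orbits, the orbits on the boundary of a Markov partition, and those given by simple cycles of its transition graph. In a periodic piece there are finitely many values of $\rho$. In a twisting region $\rho$ is linear on a two-dimensional rational cone, and if it is positive on the edges then only finitely many classes need to be examined.
\end{remark}

\subsection{Hyperbolic knots and cables}\label{corollaries}

\begin{proof}[Proof of Corollary~\ref{coro_hyp}]
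The twist coefficient is $j/N$ for an integer $j$, and we may assume $j>0$. Then $\link(K,K)=N/j$. Also $\slk(K)=2g-1$, because the pages are transverse to the flow. So $\rho(K)>1$ means $N>2gj$. The Euler--Poincar\'e formula gives $N\leq4g-2$. Hence $\rho(K)>1$ if, and only if, $j=1$ and $N>2g$.

Assume this. Relative to the global frame, the unstable line field turns $1-p_i/2$ times along a meridian of $Z_i$, and $1-j/2=1/2$ times along a meridian of $K$. Meridians generate the homology of the complement of these orbits. Therefore the left side of~\eqref{hyp_condition} is $2\rho(P)$. If $P$ is singular, one sees this by pushing it off along a prong. Theorem~\ref{main1} gives the first assertion.

Suppose that $K$ is realizable. By Proposition~\ref{prop_model} and Theorem~\ref{thm_HS} we have $\link(P,Z_i)>0$ for $P\neq Z_i$, and $\link(Z_i,Z_i)=\rho(Z_i)+\slk(Z_i)>0$. So the period $\link(P,K)$ is at least $3$. Periodic points on the boundary have period $N\geq 3$. By the Lefschetz formula, $h$ and $h^2$ both have trace $1$ on the first homology of the page. Hence
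\[
\Delta_K(t)=\det(1-th_*)=1-t+O(t^3).
\]
Since $\Delta_K$ is symmetric of degree $2g$, this excludes $g=1$. For $g=2$ it gives $\Delta_K=1-t-t^3+t^4$, which contradicts $\Delta_K(1)=\pm1$.
\end{proof}

As an example, consider the $(-2,3,7)$-pretzel knot, which has genus $5$. It is well known that its monodromy has twist coefficient $1/18$, orientable invariant foliations and no interior singularities; see~\cite{Leininger} for this mapping class. By orientability, all fixed points of a given iterate have the same index. Since $\Delta_K=1-t+t^3-\cdots$, neither $h$ nor $h^2$ has a fixed point. So~\eqref{hyp_condition} holds and the knot is realizable.

\begin{proof}[Proof of Corollary~\ref{coro_cable}]
For a composite fibered knot, the piece adjacent to the knot is periodic and its orbits are meridians. So the twist coefficient vanishes.

The cable is fibered if, and only if, $K$ is. Assume this, and let $g$ and $c$ be the genus and the twist coefficient of $K$. The suspension flow of the cable consists of that of $K$, a twisting region, and a cable space foliated by $(p,q)$-curves. The twist coefficient of the cable is $1/(pq)$, so we may assume $q>0$.

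Write classes on the companion torus as $(m,n)$, meaning $m$ longitudes and $n$ meridians. The directions in the twisting region run from $(p/q,1)$ to $(c,1)$. The flow is transverse to the meridian disks in the cable space, and to the pages of $K$ outside it. So the Poincar\'e--Hopf formula gives
\[
\rho(m,n)=n-(2g-1)m .
\]
The exceptional fiber of the cable space has $\rho=q/p-2g+1$. Hence admissibility requires $q/p>2g$. The classes $(0,1)$ and $(1,2g)$ have $\rho=1$ and must not occur in the twisting region, which forces $0<c<1/(2g)$. This says exactly that the canonical flow of $K$ is defined and satisfies $\rho(K)>1$.

Conversely, if these inequalities hold then every integral class in the twisting region has $m\geq1$ and $n>2gm$, so it has $\rho>1$. The same is true of the regular fibers and of the cable itself. The closed orbits in the exterior of $K$ have the same rotation numbers for both knots. The claim now follows from Theorem~\ref{main1}.
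\end{proof}

\section{Proof of Theorem~\ref{main2}}

Clearly (i) implies (ii), and (ii) implies (iii) by Theorem~\ref{main1}.

Assume (iii). The class $\link(\cdot,\widetilde K)$ is invariant under the antipodal map, so a multiple of it is pulled back from the exterior of $K$. The class downstairs has finitely generated kernel on the fundamental group, because its pull-back does. By Stallings' theorem~\cite{Stallings} it is fibered. Thus $K$ binds a rational open book, whose canonical flow lifts to that of $\widetilde K$. Proposition~\ref{prop_model} gives (ii).

It remains to prove that (ii) implies (i). We use the following lemma, which is proved in the appendix. We write $\zeta=x+iy$ and $X_G=-G_y\partial_x+G_x\partial_y$.

\begin{lemma}\label{lemma_twist}
Let $G:\R/\Z\times\C\to\R$ be smooth and equal to $\pi c|\zeta|^2$, with $c>0$, outside a compact set. Suppose that in time $T$ its linearized flow turns every vector by at least $aT-b$, for some $a,b>0$. Then a $1$-periodic family of compactly supported area-preserving diffeomorphisms conjugates its flow to that of a Hamiltonian $G'$ which equals $\pi c|\zeta|^2$ outside a compact set and satisfies $G'_{xx}>0$.
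\end{lemma}

Recall from~\cite{HP} that $(\C^2\setminus0)/\pm1$, with its standard Liouville form, can be identified with the complement of the zero section in $T^*S^2$. The fibers correspond to the real planes spanned by $z=(z_1,z_2)$ and $Jz=(-\bar z_2,\bar z_1)$.

Consider a centrally symmetric star-shaped hypersurface. Let $X$ span its characteristic direction, and let $V$ span its intersections with these planes. It is the unit cosphere bundle of a Finsler metric exactly when its fiber curves have nowhere vanishing curvature, that is, when
\begin{equation}\label{twist}
X,\ V,\ [X,V]\ \text{ are everywhere linearly independent.}
\end{equation}
The ellipsoids $|z_1|^2+(2c-1)|z_2|^2=2/\pi$, with $c>1/2$, have this property. Up to scale they correspond to Katok's metrics, see~\cite{HP}.

On $\{z_1\neq0\}/\pm1$ we use the coordinates
\[
t=\frac{\arg z_1}{\pi}\in\R/\Z,\qquad \zeta=\frac{z_1z_2}{|z_1|},\qquad \tau=\frac\pi2\big(|z_1|^2-|z_2|^2\big).
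\]
The Liouville form becomes $\tau\,dt+\frac12(x\,dy-y\,dx)$, and the above ellipsoid becomes $\{\tau=1-\pi c|\zeta|^2\}$. On it, $\zeta$ makes $c$ turns as $t$ increases by $1$. The lift of the orbit $\{\zeta=0\}$ has $\rho=2c$, so the constant frame of the $\zeta$-plane is homotopic to the global frame. Along a meridian of $\{z_1=0\}$, $\zeta$ makes half a turn as $t$ increases by $1$. Along $\{\zeta=0\}$ we have $Jz=|z_1|\partial_x$.

Now assume (ii). By~\cite{HS2}, every dynamically convex contact form on the standard $\RP$ has a closed orbit $L$ which lifts to a Hopf orbit and binds a rational open book with disk-like global surfaces of section as pages. We identify this open book with the one given by $t$, with binding $\{z_1=0\}$, and mark it by $K\setminus L$. Its canonical flow lifts to the one considered in Proposition~\ref{prop_braid}, so it is admissible.

Apply Proposition~\ref{prop_model} to this marked open book, and use Moser's lemma to make the area forms on the pages standard. Away from $L$, the resulting Reeb flow is a time change of the flow of $\partial_t+X_G$ on the product of $\R/\Z$ with a round disk, where $G=\pi c|\zeta|^2$ near the boundary. Positivity of the marked open book means that $c>1/2$. Extend $G$ to the plane by the same formula. By Proposition~\ref{prop_model}~(iii), Lemma~\ref{lemma_twist} applies and provides $G'$.

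For small $\epsilon>0$ we modify the ellipsoid near $\{\zeta=0\}$, replacing it by
\[
S_\epsilon=\big\{\tau=1-\epsilon^2G'(t,\zeta/\epsilon)\big\}.
\]
The two hypersurfaces agree where $|\zeta|\geq\epsilon R$, for some fixed $R$. They are $C^1$-close, so $S_\epsilon$ is star-shaped. In the rescaled coordinates $(t,\zeta/\epsilon)$ the characteristic direction is spanned by $X=\partial_t+X_{G'}$, for every $\epsilon$.

Hence the closed characteristics of $S_\epsilon$ are $L$ and the periodic orbits of $G'$. The group of compactly supported diffeomorphisms of the plane is contractible, so the conjugation changes neither link types nor rotation numbers. In the region of rigid rotation a contractible closed orbit has even period, so $\rho\geq2c>1$. The lift of $L$ has $\rho=1+1/(2c-1)$. Thus $S_\epsilon$ is dynamically convex, and it carries a link of closed characteristics isotopic to $K$.

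Finally we verify~\eqref{twist} on $\{|\zeta|\leq\epsilon R\}$. We may take $V=Jz-\beta z$, where the function $\beta$ is determined by tangency to $S_\epsilon$. In the rescaled coordinates $\beta$ is $O(\epsilon)$ with all its derivatives. Therefore $\epsilon V$ converges smoothly to a positive constant multiple of $\partial_x$ as $\epsilon\to0$. The vector fields $X$, $\partial_x$ and $[X,\partial_x]$ are linearly independent, because $G'_{xx}>0$. So~\eqref{twist} holds for small $\epsilon$, and $S_\epsilon$ is the unit cosphere bundle of a Finsler metric. This proves (i). \qed

\appendix

\section{Proof of Lemma~\ref{lemma_twist}}

The statement is in the spirit of Moser's interpolation of twist maps by convex Hamiltonians~\cite{Moser}. Here the foliation that is twisted is not given, and has to be found. Let $G=\pi c|\zeta|^2$ for $|\zeta|\geq R$.

\subsection{A twisted direction field}
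Let $\phi^s$ be the flow induced by $\partial_t+X_G$ on $\R/\Z\times\C\times\R$, where the last coordinate $\alpha$ is the lifted argument of a tangent vector. Fix $T$ so large that $\alpha\circ\phi^T>\alpha$ everywhere, and put
\[
\Theta=\frac1T\int_0^T(\alpha\circ\phi^s-2\pi cs)\,ds .
\]
Then $\partial_\alpha\Theta>0$, the difference $\Theta-\alpha$ is $\pi$-periodic in $\alpha$, and $\Theta=\alpha$ for $|\zeta|\geq R$. The derivative of $\Theta$ along the flow is $(\alpha\circ\phi^T-\alpha)/T>0$. So $\{\Theta=0\}$ defines a smooth $1$-periodic direction field $e_t$ on $\C$, equal to $\partial_x$ for $|\zeta|\geq R$. It is \emph{twisted}, in the sense that the linearized flow crosses it transversally and counterclockwise.

Since $e_t$ has no zeros, the Poincar\'e--Bendixson theorem shows that each of its leaves escapes every compact set in both directions. So the leaf which arrives from the left along the line $y=\eta$ departs to the right along a line $y=k_t(\eta)$. Here $k_t$ is a diffeomorphism of $\R$ supported in $[-R,R]$.

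\subsection{Correcting the ends}
For $x\geq R$ we replace these leaves by the graphs
\[
y=\eta+\chi\big(\delta\log(x/R)\big)\big(k_t(\eta)-\eta\big)+A^{-1}\beta(x/A)\,m_t(\eta).
\]
Here $\chi:\R\to[0,1]$ equals $1$ near $(-\infty,0]$ and $0$ on $[1,\infty)$, the function $\beta$ is supported in $[1,2]$ and has integral $1$, and $A>Re^{1/\delta}$. The function $m_t$ is determined by requiring that
\begin{equation}\label{balance}
\int(y-\eta)\,dx=0\quad\text{along each leaf.}
\end{equation}
It is supported in $[-R,R]$ and does not depend on $A$.

Choose first $\delta$ small and then $A$ large. The graphs then form a foliation. Their slope $\sigma(t,x,y)$ vanishes for $|y|\geq R$, and $\sigma$ and its first derivatives are bounded by $C\delta/x$, with $C$ independent of $\delta$. In this region the flow is generated by $\partial_t+2\pi c(x\partial_y-y\partial_x)$, and the derivative of $\arctan\sigma$ along it is $O(\delta)$. Tangent vectors turn at the rate $2\pi c$. So the modified direction field is still twisted.

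\subsection{Straightening the leaves}
For each $t$, the label $\eta$ of the leaves is now a smooth function on $\C$ without critical points, equal to $y$ outside a compact set. Define $\xi$ by $d\xi\wedge d\eta=dx\wedge dy$ and by $\xi=x$ far to the left. Far to the right, $\xi-x$ is a function of $\eta$ alone. By~\eqref{balance}, the area between two leaves in a large vertical strip equals the area between the corresponding horizontal lines. Hence this function vanishes.

Thus $\Phi_t=(\xi,\eta)$ is a $1$-periodic family of compactly supported area-preserving diffeomorphisms which map the leaves to horizontal lines. The conjugated flow has a Hamiltonian $G'$ equal to $\pi c|\zeta|^2$ outside a compact set. A horizontal vector turns under this flow at the rate $G'_{xx}$, which is positive because the horizontal direction is twisted. \qed

\end{document}
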